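\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}
\usepackage[DIV=11]{typearea}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}_0}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}

\title{$*$-isomorphism of Leavitt path algebras over $\mathbb{C}$}
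\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two countable directed graphs have isomorphic groupoids as soon as their Leavitt path algebras are $*$-isomorphic over $\C$, or over any unital subring of $\C$ closed under conjugation. This removes the hypothesis on the coefficient ring from a theorem of Carlsen. In particular, the complex Leavitt algebra $L_2$ is not $*$-isomorphic to its Cuntz splice. We also prove the isomorphism and Morita conjectures of Abrams and Tomforde for all countable graphs.
\end{abstract}

\maketitle

\section{Introduction}

The groupoid $\G_E$ of a directed graph $E$ determines both the graph $C^*$-algebra $C^*(E)$ and the \emph{Leavitt path algebras} $L_R(E)$. The $C^*$-algebra does not determine the groupoid. The graph $E_2$ with one vertex and two loops and its Cuntz splice $E_{2-}$ have isomorphic $C^*$-algebras \cite{Ror}, although the sign of $\det(I-A_E)$, where $A_E$ is the adjacency matrix, tells their groupoids apart. Whether Leavitt path algebras detect this sign is a central problem in the subject (see \cite{Rui}).

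Johansen and S{\o}rensen \cite{JS} proved that $L_\Z(E_2)$ and $L_\Z(E_{2-})$ are not $*$-isomorphic. Carlsen \cite{Car} then proved that the $*$-algebra $L_R(E)$ determines $\G_E$ whenever $R$ is a \emph{kind} subring of $\C$, meaning that $\lambda_0=\sum_{i=0}^n|\lambda_i|^2$ forces $\lambda_1=\dots=\lambda_n=0$ in $R$. Over a kind ring all projections are diagonal. Rigby \cite{Rig} and Steinberg \cite{Ste} carried this argument over to ample groupoids, and Steinberg showed that kindness is exactly what makes all $*$-homomorphisms diagonal preserving. No ring containing $1/2$ is kind, so this approach says nothing about fields.

We show that Carlsen's conclusion nevertheless holds for every $R$ (Theorem~\ref{main}). A given $*$-isomorphism may now move the diagonal, so the groupoid isomorphism has to be constructed separately. The closest result over fields that we know is that of Bilich and Dor-On \cite{BD}, who recover strong shift equivalence of finite graphs from a \emph{graded} Morita equivalence. We make no assumption about gradings.

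Abrams and Tomforde \cite{AT} conjectured that a ring isomorphism, or Morita equivalence, of complex Leavitt path algebras implies the same relation between the graph $C^*$-algebras. Eilers, Restorff, Ruiz and S{\o}rensen \cite{ERRS} confirmed this for graphs with finitely many vertices. Our construction gives both conjectures for all countable graphs (Theorem~\ref{ring}).

The proof has two parts. Proposition~\ref{orient} shows that an equivalence respecting the involutions preserves a refinement of the sign of $\det(I-A_E)$. The idea is that closed paths and their adjoints occur in conjugate pairs in the Hochschild complex, and so cannot affect an orientation. Proposition~\ref{match} shows that these signs, one for each finite non-cyclic component, are the only obstruction to matching two arbitrary graphs.

Section~\ref{defs} fixes notation, Section~\ref{results} states the results and says what remains open, and Section~\ref{proofs} contains the proofs.

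\section{Definitions and notation}\label{defs}

\subsection{Directed graphs}
All graphs $G=(G^0,G^1,s,r)$ are countable, and our conventions are those of \cite{Car}. For $H\subseteq G^0$, let $G_H$ be the subgraph induced on $H$. The set $H$ is \emph{hereditary} if no edge leaves it. A \emph{component} is a maximal strongly connected set $c$ of vertices that contains a cycle. We call it \emph{cyclic} if $G_c$ is a single cycle, \emph{rigid} if $G_c$ has finitely many edges and is not a single cycle, and \emph{infinite} otherwise. Vertices in no component are \emph{transient}.

Let $G$ be row-finite, so that $G^0_{\rm reg}$ consists of the vertices that are not sinks. We write $\N^{(X)}$ and $\Z^{(X)}$ for the finitely supported vectors on a set $X$. The \emph{row} at $v\in G^0_{\rm reg}$ is $G(v)=\sum_{s(e)=v}r(e)\in\N^{(G^0)}$, and the rows determine $G$. Define
\[
\partial=\partial_G:\Z^{(G^0_{\rm reg})}\to\Z^{(G^0)},\qquad \partial v=G(v)-v.
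\]
A vector $a\in\N^{(G^0)}$ \emph{reaches} $w$ if a path, possibly of length $0$, leads from its support to $w$.

\subsection{Graph algebras}\label{algs}
A \emph{$*$-subring} of $\C$ is a unital subring $R$ closed under conjugation. For row-finite $G$, the $*$-algebra $L_R(G)$ is universally generated by orthogonal projections $v\in G^0$ and by the entries of columns $g_v=(e^*)_{s(e)=v}$, $v\in G^0_{\rm reg}$, that are \emph{unitary from $v$ to $G(v)$}. This means that $g_vv=g_v$, $g_v^*g_v=v$ and $g_vg_v^*=\operatorname{diag}(r(e))_{s(e)=v}$. The same relations define $C^*(G)$. For arbitrary graphs, the diagonals $D_R(E)$ and $\D(E)$, and the groupoid $\G_E$, see \cite[Section 2]{Car}. Basic facts about $L_\C(G)$ are taken from \cite{AAS}.

Every graph $E$ has a \emph{desingularisation} $\tilde E$, which is row-finite and has no sinks \cite{DT,Tom}. The algebras $L_R(E)$ and $C^*(E)$ are the full corners of $L_R(\tilde E)$ and $C^*(\tilde E)$ cut out by $E^0\subseteq\tilde E^0$. By construction, every vertex of $\tilde E$ is reached from $E^0$, and the rigid components of $E$ and $\tilde E$ correspond.

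\subsection{The graph monoid}
Let $G$ be row-finite. An \emph{expansion} at $v$ replaces a summand $v$ of a vector in $\N^{(G^0)}$ by $G(v)$, and a \emph{contraction} is the reverse. A \emph{chain} from $a$ to $b$ is a finite sequence of such steps. Its \emph{count} $x\in\Z^{(G^0_{\rm reg})}$ records expansions minus contractions, so $b-a=\partial x$. A chain gives a unitary matrix over $L_\Z(G)$ from $a$ to $b$. Write $x=x^+-x^-$ for the positive and negative parts, and $|x|=x^++x^-$. Expanding $x^+$ and contracting $x^-$ shows:
\begin{equation}\label{stable}
\text{if $b-a=\partial x$, there is a chain from $a+|x|$ to $b+|x|$ with count $x$.}
\end{equation}

The monoid $M_G$ is $\N^{(G^0)}$ modulo chains, and $\gen a$ denotes the order-ideal generated by $a$. Put $X_a=\bigoplus_v(vL_\C(G))^{a_v}$. We use the following results of \cite{AMP}.
\begin{itemize}
\item The map $a\mapsto X_a$ identifies $M_G$ with the isomorphism classes in the category $\PP(G)$ of finitely generated projective $L_\C(G)$-modules. Likewise, $M_G$ is the monoid of classes of projections over $C^*(G)$.
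\item $M_G$ is \emph{separative}: if $a+z=b+z$ and $z\in\gen a=\gen b$, then $a=b$.
\item A vector lies in $\gen a$ exactly when it can be expanded to one supported on vertices reached by $a$. In particular, $a$ reaches every sink and every cycle lying in $\gen a$.
\end{itemize}
If $H$ is hereditary, then $L_\C(G_H)$ is a corner of $L_\C(G)$, so $M_{G_H}$ embeds in $M_G$.

\section{The main result}\label{results}

\begin{theorem}\label{main}
For countable graphs $E,F$ and arbitrary $*$-subrings $R,S$ of $\C$, the following conditions are equivalent.
\begin{enumerate}
\item $L_R(E)\cong L_R(F)$ as $*$-algebras over $R$.
\item Some $*$-algebra isomorphism $L_S(E)\to L_S(F)$ carries $D_S(E)$ onto $D_S(F)$.
\item Some $*$-isomorphism $C^*(E)\to C^*(F)$ carries $\D(E)$ onto $\D(F)$.
\item $\G_E\cong\G_F$ as topological groupoids.
\end{enumerate}
\end{theorem}

For kind $R$, and in particular for $R=\Z$, this is \cite[Theorem 1]{Car}. Taking $S=\Z$ and applying \cite{JS} gives the following.

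\begin{corollary}
The $*$-algebras $L_R(E_2)$ and $L_R(E_{2-})$ are not isomorphic for any $*$-subring $R$ of $\C$, including $\mathbb Q$, $\R$ and $\C$.
\end{corollary}

Without involutions we obtain the next result.

\begin{theorem}\label{ring}
Let $E$ and $F$ be countable graphs.
\begin{enumerate}
\item[(a)] If the rings $L_\C(E)$ and $L_\C(F)$ are isomorphic, then $C^*(E)\cong C^*(F)$. If they are Morita equivalent, then $C^*(E)$ and $C^*(F)$ are strongly Morita equivalent.
\item[(b)] If the rings $L_\C(E)$ and $L_\C(F)$ are isomorphic and $E$ has no rigid component, then $\G_E\cong\G_F$.
\end{enumerate}
\end{theorem}

\begin{remark}
Carlsen asked whether ring isomorphic Leavitt path algebras can have non-isomorphic groupoids. Part (b) rules this out over $\C$, and by extension of scalars over $\Z$, for graphs without rigid components. These include all graphs with disjoint cycles and all infinite strongly connected graphs. We do not settle the question in general, and we do not decide whether $L_\C(E_2)\cong L_\C(E_{2-})$ as rings. Over $\C$, our proof reduces the problem to the following one about finite graphs, where the sign is that of Section~\ref{pres}.
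\end{remark}

\begin{question}
Does every Morita equivalence between the complex Leavitt path algebras of two finite, strongly connected, non-cyclic graphs have sign $+1$?
\end{question}

\section{Proof of the main result}\label{proofs}

\subsection{The index of an isomorphism}
In this subsection $G$ is row-finite. A function of isomorphisms $g:X_a\to X_b$ with values in an abelian group is \emph{additive} if it turns composites and direct sums into sums.

\begin{lemma}\label{index}
There is an additive function $\ind=\ind_G$ with values in $\Z^{(G^0_{\rm reg})}$ such that $\ind(g_v)=v$ and $\partial\ind(g)=b-a$. It maps $K_1(L_\C(G))$ onto $\ker\partial$, with kernel the maximal divisible subgroup. If an additive function $j$ vanishes on scalar automorphisms, as it must when its values lie in a free abelian group, then $j=U\circ\ind$, where $U(v)=j(g_v)$.
\end{lemma}

\begin{proof}
By \cite{ABC} there is an exact sequence
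\[
(\C^\times)^{(G^0)}\to K_1(L_\C(G))\to\Z^{(G^0_{\rm reg})}\xrightarrow{\ \partial\ }\Z^{(G^0)}\to K_0(L_\C(G))\to0
\]
whose first map is given by scalar automorphisms. The image of that map is therefore the maximal divisible subgroup.

The Cohn algebra of $G$ is the Leavitt path algebra of a graph whose $\partial$ is injective (see \cite[Theorem 1.5.18]{AAS}). By the same sequence, its $K_1$ is divisible and its $K_0$ is $\Z^{(G^0)}$. It is an extension of $L_\C(G)$ by a sum of matrix algebras, whose $K_0$ is free on the idempotents $v-\sum_{s(e)=v}ee^*$. The modules $X_a$ lift canonically to the Cohn algebra, so $g$ defines a class $\ind(g)$ in the relative $K_0$-group $\Z^{(G^0_{\rm reg})}$. This function is additive and satisfies the two formulas. By exactness, the classes of automorphisms of index $0$ form a divisible group.

If $x=\ind(g)$, then $g\oplus1$ differs from the chain in \eqref{stable} by an automorphism of index $0$. This gives $j(g)=U(x)$. Surjectivity onto $\ker\partial$ also follows from \eqref{stable}.
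\end{proof}

By the last assertion of the lemma, the index is compatible with passing to hereditary subgraphs and to quotient graphs. In particular, if $a$ and $b$ are supported in a hereditary set, then so is $\ind(g)$.

\begin{lemma}\label{chain}
If $\gen a=\gen b$, the vector $x$ is supported on vertices in $\gen a$, and $b-a=\partial x$, then there is a chain from $a$ to $b$ with count $x$.
\end{lemma}

\begin{proof}
By \eqref{stable} and separativity there is some chain from $a$ to $b$. Subtracting its count, we may assume that $a=b$ and $\partial x=0$. Each vertex of the support $Y$ of $x$ then receives an edge from $Y$. It is therefore reached within $Y$ from a simple cycle, and $a$ reaches that cycle.

Identify a simple cycle $\sigma$ in $Y$ with the sum of its vertices. Expand $a$ until it meets $\sigma$, go once round $\sigma$, and undo the initial expansions. This is a chain from $a$ to $a+\partial\sigma$ with count $\sigma$, and $\partial\sigma$ is the sum of the ranges of the exits of $\sigma$. Hence every vertex $u$ reached through an exit is \emph{absorbed}, meaning that $a+u\le a$ in $M_G$.

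If $u\in Y$ is not absorbed, then no path to $u$ from a simple cycle in $Y$ uses an exit of that cycle. So $u$ lies on a simple cycle that receives no other edge from $Y$, and $x$ is constant on this cycle. Thus $x=\sigma_1-\sigma_2+y$, where the $\sigma_i$ are sums of cycles and $y$ is supported on absorbed vertices.

There is a chain from $a$ to some $a+z$ with $z\ge|y|$ coordinatewise. Apply it to $a+\partial\sigma_1$, pass to $a+\partial\sigma_2+z$ by \eqref{stable}, and then undo it. The resulting chain $a\to a+\partial\sigma_1\to a+\partial\sigma_2\to a$ has count $x$.
\end{proof}

\subsection{A sign for almost complex-linear maps}
The sign defined here is an algebraic analogue of the one separating the two components of the restricted orthogonal group \cite{PS}.

A \emph{polarised space} is a real vector space $V$ with a complex structure on a subspace $V_1$ of finite codimension. Complex subspaces of finite codimension in $V_1$ are called \emph{cofinite}. A real-linear map $V\to V'$ is \emph{admissible} if it maps some cofinite subspace complex-linearly into $V_1'$. Sums, composites and inverses of admissible maps are admissible.

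The kernel or image $N$ of an admissible map contains a complex subspace $N_1$ with finite codimension. Take a complex complement of $N_1$ in $V_1$, shrink it by finitely many dimensions so that it meets $N$ trivially, and enlarge it to a real complement of $N$. This polarises $N$ and $V/N$, and provides an admissible retraction onto $N$ and an admissible section of $V\to V/N$.

Fix an orientation of $V/V_1$. Together with the complex orientation of $V_1/U$, it orients $V/U$ for each cofinite $U$. If an admissible automorphism $g$ is complex-linear on $U$, let $\eps(g)=\pm1$ be the sign of the induced map $V/U\to V/gU$. This is independent of the choices, and is multiplicative for composites and direct sums. It is the sign of the determinant in finite dimensions, and is $1$ for complex-linear automorphisms. It is also $1$ for unipotent $g$, since such a $g$ is the square of a polynomial in $g$.

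\begin{lemma}\label{homotopy}
Let $h(z)$, $z\in\R$, be automorphisms of $V$ such that $h(z)$ and $h(z)^{-1}$ are polynomials in $z$ with admissible coefficients. Then $\eps(h(z))$ is constant.
\end{lemma}

\begin{proof}
Choose a cofinite $U$ on which the coefficients of $h^{-1}$ are complex-linear, and a cofinite $U'$ that the coefficients of $h$ map complex-linearly into $U$. The maps $h(z):V/U'\to V/U$ form a continuous family of surjections with complex kernels $h(z)^{-1}U/U'$. The orientation they induce on $V/U$ is therefore constant.
\end{proof}

Let $d$ be an admissible endomorphism of $V$, and let $\theta:\ker d\to\coker d$ be an admissible isomorphism. Choose an admissible retraction $\rho:V\to\ker d$ and section $\iota:\coker d\to V$, and put
\[
\eps(d,\theta)=\eps(d+\iota\theta\rho).
\]
Other choices of $\rho$ and $\iota$ multiply $d+\iota\theta\rho$ by unipotents, so this is well defined. For admissible automorphisms $g,h$ we have
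\begin{equation}\label{rule1}
\eps(gdh^{-1},g\theta h^{-1})=\eps(g)\eps(h)\eps(d,\theta).
\end{equation}
If $N$ is the image of an admissible map, $dN\subseteq N$, and $d$ is unipotent on $V/N$, then
\begin{equation}\label{rule2}
\eps(d,\theta)=\eps(d|_N,\theta).
\end{equation}
Indeed, $d$ and $d|_N$ have the same kernel and cokernel, and we can choose $\iota$ with values in $N$. Then $d+\iota\theta\rho$ is $(d+\iota\theta\rho)|_N\oplus1$ times a unipotent.

\subsection{Finite strongly connected graphs}\label{finite}
In this subsection each of $E$ and $F$ consists of a single rigid component. We let $\A$ be a unital complex $*$-algebra with projections $1_E$ and $1_F$, each generating $\A$ as an ideal, such that $1_E\A1_E=L_\C(E)$ and $1_F\A1_F=L_\C(F)$ as $*$-algebras. We identify $\coker\partial_E$ with $\coker\partial_F$ through $K_0(\A)$, and $\ker\partial_E$ with $\ker\partial_F$ through $K_1(\A)$ and the index.

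\begin{proposition}\label{orient}
Regard $\partial_E$ and $\partial_F$ as real matrices. For every isomorphism $\theta$ from their common kernel to their common cokernel, $\eps(-\partial_E,\theta)=\eps(-\partial_F,\theta)$. In particular, $\det(I-A_E)=\det(I-A_F)$.
\end{proposition}

Put $L=L_\C(E)$. Let $\Lambda\subseteq L$ be the span of all paths, and $I$ the span of those of positive length. Define $\Lambda'$ and $I'$ likewise for $F$. Products of subspaces denote linear spans. We have $L=\Lambda\Lambda^*$, $\Lambda^*\Lambda=\Lambda+\Lambda^*$ and $1_E=\sum_{|\mu|=k}\mu\mu^*$. Moreover,
\begin{equation}\label{deep}
\text{if $C\subseteq L$ is finite-dimensional, then $CI^k\subseteq\Lambda$ for large $k$.}
\end{equation}

Put $\mathsf P_E=\bigoplus_{v\in E^0}\A v\otimes v\A$ and $t_E(a\otimes b)=\sum_{e\in E^1}ae\otimes e^*b$. Multiplication gives the standard projective bimodule resolution
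\begin{equation}\label{res}
0\to\mathsf P_E\xrightarrow{1-t_E}\mathsf P_E\to\A\to0.
\end{equation}
By Morita invariance it suffices to check exactness for $\A=L$. The formulas $D(v)=0$, $D(e)=s(e)\otimes e$ and $D(e^*)=-e^*\otimes s(e)$ define a derivation with
\begin{equation}\label{der}
(1-t_E)D(a)=\omega a-a\omega,\qquad\omega=\textstyle\sum_v v\otimes v.
\end{equation}
The map $h(a\otimes b)=aD(b)$ satisfies $h(1-t_E)=1$ and $(1-t_E)h(a\otimes b)=a\otimes b-ab\omega$, which proves exactness. In general, add to $\omega$ a preimage of $1-1_E$ in $(1-1_E)\mathsf P_E(1-1_E)$. Then \eqref{der} extends $D$ to a derivation $D_E:\A\to\mathsf P_E$.

We first show that $\A$ knows which elements are paths, up to bounded changes at both ends.

\begin{lemma}\label{paths}
There is a finite-dimensional $C\subseteq\A$ with $\Lambda'\subseteq C\Lambda C$. The same holds with $\Lambda$ and $\Lambda'$ interchanged.
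\end{lemma}

\begin{proof}
We have $\A=C_0\Lambda\Lambda^*C_0$ for a finite-dimensional $C_0$. Since $E$ is finite, the Leibniz rule gives a finite-dimensional $C$ such that, for $N=C\Lambda C$ and $N'=C\Lambda^*C$, every component of every $D_F(a)$ lies in $N\otimes\A+\A\otimes N'$. For a vertex $w$ and a path $\nu$ of $F$, this says that
\begin{equation}\label{cut}
\sum_{\nu=\alpha\beta,\ r(\alpha)=w,\ |\beta|\ge1}\alpha\otimes\beta=0\quad\text{in }(\A/N)\otimes(\A/N').
\end{equation}

We claim that some path of positive length starting at $w$ lies outside $N'$. Take the left $L$-module with basis the eventually periodic infinite paths of $E$, and induce it to $\A$. For every vector $\xi$ in the induced module, $N'\xi$ is finite-dimensional. As $w$ generates $\A$ as an ideal, we can choose $\xi=w\xi\ne0$. Let $\sigma,\tau$ be distinct first-return paths at $w$. Then $(\sigma^j\tau)^*\sigma^k\tau=\delta_{jk}w$, so the vectors $\sigma^k\tau\xi$ are linearly independent. This proves the claim.

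Let $\beta$ be a shortest such path. If some path ending at $w$ were outside $N$, take a shortest one, $\alpha$. For $\nu=\alpha\beta$ the sum \eqref{cut} would have exactly one nonzero term, which is impossible.
\end{proof}

\begin{lemma}\label{lattice}
There is a $\Lambda'$-$\Lambda$-subbimodule $P\subseteq1_F\A1_E$, finitely generated and projective over $\Lambda$, such that multiplication identifies $P\otimes_\Lambda L$ with $1_F\A1_E$, and
\[
P^*P\subseteq\Lambda+\Lambda^*,\qquad (I')^nP\subseteq PI\quad\text{for some }n.
\]
\end{lemma}

\begin{proof}
Choose a finite-dimensional $Q\subseteq1_F\A1_E$ with $1_F\in QQ^*$ and $1_E\in Q^*Q$. Put $P=\Lambda'QI^k$. By Lemma~\ref{paths} and \eqref{deep}, we have $Q^*P\subseteq\Lambda$ if $k$ is large. So $P$ embeds in a free module, and is projective because path algebras are hereditary. Also $QI^k\subseteq P\subseteq Q\Lambda$. Hence $P$ is finitely generated, $PL=1_F\A1_E$, and $P^*P\subseteq\Lambda^*Q^*P\subseteq\Lambda^*\Lambda$.

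If $\xi\in P\otimes_\Lambda L$ multiplies to $0$, then for large $m$ the space $\xi I^m$ lies in $P\otimes1_E$ and so vanishes. Thus $\xi=\sum_{|\mu|=m}\xi\mu\mu^*=0$.

Finally, $1_F\in QI^{k+1}Q^*C$, where $C=\sum_{|\mu|=k+1}Q\mu^*Q^*\subseteq L_\C(F)$. Choose $n$ with $C(I')^n\subseteq\Lambda'$. Then $(I')^nP\subseteq QI^{k+1}Q^*P\subseteq QI^{k+1}\subseteq PI$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{orient}]
\emph{Step 1: two models of Hochschild homology.}
Dividing $\mathsf P_E$ by commutators, through $a\otimes b\mapsto ba$, turns $1-t_E$ into the operator $1-T_E$ on $\bigoplus_v vLv$, where $T_E(a)=\sum_e e^*ae$. Its kernel and cokernel are $HH_1(\A)$ and $HH_0(\A)$. The conjugation $a\otimes b\mapsto b^*\otimes a^*$ commutes with $t_E$ and induces $a\mapsto a^*$. A subscript $h$ will denote the real subspace fixed by a conjugation.

Polarise $W=(\Lambda+\Lambda^*)_h$ by the copy $\{a+a^*:a\in I\}$ of $I$. Put $V_E=\bigoplus_v vWv$ and $d_E=(1-T_E)|_{V_E}$. By \eqref{deep}, every self-adjoint element is moved into $V_E$ by a power of $T_E$. So the kernel and cokernel of $d_E$ are $H_1=HH_1(\A)_h$ and $H_0=HH_0(\A)_h$. The same holds for $F$. In Steps 2 and 3 we show that the resulting identifications are admissible, and that
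\begin{equation}\label{big}
\eps(d_E,\Theta)=\eps(d_F,\Theta)
\end{equation}
for every admissible isomorphism $\Theta:H_1\to H_0$.

\emph{Step 2: two resolutions over a positively graded ring.}
Take $P$ from Lemma~\ref{lattice}, and put
\[
M=\{a\in1_E\A1_F:aP\subseteq\Lambda\}=\Hom_\Lambda(P,\Lambda).
\]
This is a $\Lambda$-$\Lambda'$-bimodule, finitely generated and projective over $\Lambda$. It satisfies $L\otimes_\Lambda M=1_E\A1_F$ and $M(I')^n\subseteq IM$. The $\Lambda$-$\Lambda^*$-bimodules
\[
\mathsf N=\bigoplus_{v\in E^0}\Lambda v\otimes v\Lambda^*\subseteq\mathsf P_E,\qquad
\mathsf M=\bigoplus_{w\in F^0}Mw\otimes wM^*\subseteq\mathsf P_F
\]
are finitely generated and projective. They carry the injective endomorphisms $\alpha=1-t_E$ and $\beta=1-t_F$.

We claim that multiplication identifies both cokernels with $L$. Let $Z=\coker\beta$. As $t_F$ is nilpotent on $\mathsf M/I\mathsf M$, the snake lemma shows that $I\otimes_\Lambda Z\to Z$ is bijective. This is the map $\bigoplus_e r(e)Z\to Z$, $(z_e)\mapsto\sum ez_e$. The components of its inverse define operators $e^*$ that make $Z$ a left $L$-module. The same argument on the right makes $Z$ an $L$-bimodule. The inclusions of $\Lambda$ and $\Lambda^*$ in $L$ are ring epimorphisms, so $Z=L\otimes_\Lambda Z\otimes_{\Lambda^*}L$. This is the cokernel of $1-t_F$ on $1_E\mathsf P_F1_E$, which is $L$. The argument for $\alpha$ is the same.

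Let $\OO=(\Lambda\otimes(\Lambda^*)^{\rm op})_h$. This is a real algebra, graded by total path length. Then $\alpha$ and $\beta$ give projective resolutions of the left $\OO$-module $L_h$, with augmentations $p:\mathsf N_h\to L_h$ and $q:\mathsf M_h\to L_h$. Choose module maps $\phi,\psi$ with $q\phi=p$ and $p\psi=q$. On $\mathsf N_h\oplus\mathsf M_h$ put
\[
g=\begin{pmatrix}1&0\\\phi&1\end{pmatrix}\begin{pmatrix}1&-\psi\\0&1\end{pmatrix}.
\]
Since $(0,q)g=(p,0)$, there is an automorphism $k$ with
\begin{equation}\label{schanuel}
g(\alpha\oplus1)=(1\oplus\beta)k.
\end{equation}

\emph{Step 3: comparison of the signs.}
The rule $m\cdot(a\otimes b)=bma$ makes $W$ a right $\OO$-module. By \eqref{deep}, $\OO$ acts by admissible maps. So $W\otimes_\OO-$ turns finitely generated projective modules, regarded as summands of free ones, into polarised spaces, and turns their homomorphisms into admissible maps.

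We claim that $\eps(W\otimes g)=\eps(W\otimes k)=1$. The first holds because $g$ is a product of unipotents. For the second, extend $k$ by the identity to a matrix in $GL_m(\OO)$. Multiplying degree $j$ by $z^j$ is an endomorphism of $\OO$. By Lemma~\ref{homotopy} we may therefore replace this matrix by its degree $0$ part. Modulo positive degrees, $\alpha$ is the identity and $\beta$ is unipotent. So by \eqref{schanuel} the degree $0$ part is a product of unipotents, and the claim follows.

We have $W\otimes\mathsf N_h=V_E$. To describe $V'=W\otimes\mathsf M_h$, take dual bases $p_i\in P$ and $m_i\in M$, so that $\sum p_im_i=1_F$. They show that
\[
V'=\Bigl\{a\in\bigoplus_{w\in F^0}(w\A w)_h:P^*aP\subseteq\Lambda+\Lambda^*\Bigr\},
\]
polarised through the embedding $a\mapsto(p_i^*ap_j)_{i,j}$. The map $W\otimes\beta$ is $d'=(1-T_F)|_{V'}$.

Since $P^*P\subseteq\Lambda+\Lambda^*$, we have $V_F\subseteq V'$. This inclusion is admissible, because $p_i^*(I')^{nl}p_j\subseteq p_i^*PI^l\subseteq I$ for large $l$. By Lemma~\ref{paths},
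\[
V'\subseteq\sum_{i,j}m_i^*(\Lambda+\Lambda^*)m_j\subseteq C(\Lambda'+\Lambda'^*)C
\]
for a finite-dimensional $C\subseteq L_\C(F)$. So a single power of $T_F$ maps $V'$ into $V_F$, by \eqref{deep}.

After extension of scalars, $(k,g)$ is a map between resolutions of $\A$ lifting the identity. It therefore induces the identifications of Step 1, and these are admissible. Now \eqref{rule1} and \eqref{rule2} give $\eps(d_E,\Theta)=\eps(d',\Theta)=\eps(d_F,\Theta)$, which is \eqref{big}.

\emph{Step 4: cancelling the closed paths.}
Modulo commutators, $D_E$ induces Connes' operator $B:HH_0(\A)\to HH_1(\A)$ (compare the $X$-complex of \cite{CQ}). Changing $\omega$ in \eqref{der} changes $D_E$ by an inner derivation, and a map of resolutions preserves \eqref{der}. So $D_F$ induces the same operator. It kills vertices. For a closed path $\mu$, the element $B[\mu]$ is the sum of the $|\mu|$ rotations of $\mu$, and $B[\mu^*]=-(B[\mu])^*$. Hence $iB$ maps $H_0$ to $H_1$.

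Write $V_E=\R^{E^0}\oplus Z_E$, where $Z_E$ is the complex span of the closed paths of positive length. The operator $d_E$ is $-\partial_E$ on the first summand, and $1$ minus rotation on the second. On homology, $iB$ vanishes on the first summand and is a complex-linear isomorphism on the second. Thus
\[
\ker iB=\coker\partial_E,\qquad\coker iB=\ker\partial_E,
\]
and likewise for $F$.

These are the identifications used in the proposition. For the first, use the trace $K_0(\A)\to HH_0(\A)$. For the second, use the Dennis trace $K_1(\A)\to HH_1(\A)$, which sends $u$ to the class of $\operatorname{tr}(uD_E(u^{-1}))$. Like $B$, it does not depend on the graph. The same formula defines an additive function on all isomorphisms $X_a\to X_b$. It kills scalars and sends $g_v$ to $v$, so it is the index by Lemma~\ref{index}.

Let $\Theta_E:H_1\to H_0$ be $\theta$ on the first summand and $(iB)^{-1}$ on the second. The second summand contributes a complex-linear automorphism, so $\eps(d_E,\Theta_E)=\eps(-\partial_E,\theta)$. Define $\Theta_F$ in the same way. Both $\Theta_E^{-1}$ and $\Theta_F^{-1}$ have the form $iB+\iota\theta^{-1}\rho$, for an admissible retraction $\rho$ onto $\ker iB$ and a section $\iota$ of $H_1\to\coker iB$. They therefore differ by admissible unipotents, and \eqref{big} gives $\eps(-\partial_E,\theta)=\eps(-\partial_F,\theta)$. The last assertion follows because $K_0(\A)$ determines the absolute value of the determinant.
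\end{proof}

\subsection{Presentations}\label{pres}
A \emph{presentation} of an additive category $\PP$ is a row-finite graph $G$ without sinks, together with an additive equivalence $\PP(G)\to\PP$. We write $X_v$ and $g_v^G$ for the images of $vL_\C(G)$ and $g_v$, and we identify $M_G$ with the monoid of isomorphism classes in $\PP$. We may replace any $X_v$ by an isomorphic object.

Suppose that $G$ and $G'$ are presentations with $G^0\subseteq G'^0$ and the same objects on $G^0$. Then Lemma~\ref{index} gives
\begin{equation}\label{change}
\ind_{G'}=U\circ\ind_G,\qquad U(v)=\ind_{G'}(g_v^G).
\end{equation}
The matrix $U$ is invertible if $G^0=G'^0$.

The following operations produce new presentations.
\begin{enumerate}
\item[(S)] Add a source $v$, with any nonzero object $X_v$, any row $a$ such that $X_a\cong X_v$, and any isomorphism $g_v:X_v\to X_a$.
\item[(R)] Given a chain from $G(v)$ to $b$ with no step at $v$, replace the row at $v$ by $b$ and compose $g_v$ with the chain.
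\item[(L)] If $G(v)=v$, replace $g_v$ by its inverse.
\end{enumerate}
By the universal property, (R) and (L) induce $*$-isomorphisms of the algebras $L_\Z(G)$ and $C^*(G)$, and (S) induces inclusions as full corners. These maps fix all vertices, and all edges not emitted by $v$.

For a component $c$, let $J_c$ be the order-ideal generated by the ranges of the edges leaving $c$. It consists of the elements of $\gen c$ that do not generate $\gen c$. Let $\PP_c$ be the category of objects in $\gen c$, modulo morphisms that factor through objects in $J_c$. It depends only on $\gen c$, and $G_c$ presents it.

\begin{lemma}\label{components}
Let $E$ and $F$ be presentations of $\PP$. For every component $c_E$ of $E$ there is a unique component $c_F$ of $F$ with $\gen{c_F}=\gen{c_E}$. The two are both cyclic, both rigid or both infinite.
\end{lemma}

\begin{proof}
Write $c=c_E$. The subgraph of $F$ on the vertices in $\gen c\setminus J_c$ also presents $\PP_c$. It has a cycle, since a Leavitt path algebra over $\C$ is von Neumann regular exactly when the graph is acyclic. This gives $c_F$. Two components generating the same order-ideal reach each other, so $c_F$ is unique.

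In the cyclic case, the nonzero endomorphism rings in $\PP_c$ are matrix rings over $\C[t,t^{-1}]$. Otherwise they are purely infinite simple with centre $\C$, and they are finitely generated algebras if $c$ is finite. Suppose that $c$ is infinite and $v\in c$. Any finite subset of $vL_\C(E_c)v$ lies in $vL_\C(K)v$, where $K$ is a subgraph of $E_c$ given by finitely many rows and containing a cycle through $v$. This subalgebra is not simple, because $v$ reaches a sink of $K$. So $vL_\C(E_c)v$ is not finitely generated.
\end{proof}

We write $c$ for the pair $c_E,c_F$. If $c$ is rigid, add the vertices of $c_F$ to $E_c$ as sources, and those of $c_E$ to $F_c$. This gives two presentations of $\PP_c$ on the vertex set $c_E\sqcup c_F$. The \emph{sign} of $c$ is the determinant of the matrix $U$ relating them in \eqref{change}. Other choices at the sources change $U$ by elementary operations, so the sign is well defined.

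A \emph{twin pair} in $G$ consists of distinct vertices $u,u'$ such that, for some $q\in\N^{(G^0)}$,
\[
G(u)=2u+u'+2q,\qquad G(u')=2u+2u'+3q.
\]
To \emph{switch} the pair is to replace these rows by $3u+u'+3q$ and $u+2u'+2q$. This interchanges $\partial u$ and $\partial u'$, and does not affect reachability.

If $u$ lies in a non-cyclic component and $G(u')=u$, then operations (R) at $u$ and $u'$ make them a twin pair. First expand the row at $u$ along two first-return paths, to get $2u+q$. Then change the rows at $u,u',u,u'$ in turn to
\begin{equation}\label{twin}
u+u'+q,\qquad u+u'+q,\qquad 2u+u'+2q,\qquad 2u+2u'+3q.
\end{equation}

The next lemma uses the localisation idea behind the invariance of the Cuntz splice, which goes back to Cuntz (see \cite{Ror,ERRS,Rui}). It is needed only for Theorem~\ref{ring}(a).

\begin{lemma}\label{switch}
If $G$ and $G'$ differ by switches, in either direction, at a family of disjoint pairs, then there is an isomorphism $C^*(G)\to C^*(G')$ fixing all vertex projections.
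\end{lemma}

\begin{proof}
Let $\Gamma$ consist of a twin pair in which $q$ is a single sink, and let $\Gamma'$ be its switch. In both $C^*$-algebras the only nontrivial ideal is the algebra of compact operators generated by $q$, and the quotient is purely infinite simple with trivial $K$-theory. Both have $K_1=0$ and $K_0=\Z[q]$, with $[u]=[u']=[1]=-[q]$. Unital graph $C^*$-algebras are classified by ordered reduced filtered $K$-theory with the class of the unit \cite[Section 3]{ERRS}. So there is an isomorphism $\phi:C^*(\Gamma')\to C^*(\Gamma)$.

The minimal projections $\phi(q)$ and $q$ are equivalent, so $\phi$ is the identity on $K_0$. By separativity the full projections $\phi(u)$ and $u$ are equivalent, and so are $\phi(u')$ and $u'$. After conjugation by a unitary, $\phi$ fixes all three vertices.

Now fix vertex projections for $G$ in a $C^*$-algebra. To give the unitaries $g_u,g_{u'}$ of a twin pair is to give a representation of $C^*(\Gamma)$ by matrices on $u\oplus u'\oplus q$ that sends the three vertices to the coordinate projections. Composing with $\phi$ or $\phi^{-1}$ at every pair therefore gives a natural bijection between representations of $C^*(G)$ and of $C^*(G')$ with the same vertex projections.
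\end{proof}

\subsection{Matching two presentations}
The next proof is a back-and-forth construction. Its treatment of rigid components is a form of the positive factorisation method of Franks and Boyle \cite{Fra,Boy}. That no sign arises at infinite components parallels the results on infinite emitters in \cite{Sor,RT}.

\begin{proposition}\label{match}
Let $E$ and $F$ be presentations of $\PP$. Suppose that every rigid component of sign $-1$ contains a twin pair in each of $E$ and $F$. Then there are row-finite graphs $E_\infty$ and $F_\infty$ on a common vertex set containing $E^0$ and $F^0$, with objects $X_v$ extending the given ones up to isomorphism, such that:
\begin{enumerate}
\item $L_\Z(E)$ and $C^*(E)$ are $*$-isomorphic, by maps fixing the vertices, to the corners of $L_\Z(E_\infty)$ and $C^*(E_\infty)$ cut out by $E^0$. These corners are full, and $v\mapsto X_v$ identifies $M_{E_\infty}$ with the monoid of $\PP$. The same holds for $F$.
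\item $E_\infty$ and $F_\infty$ have the same rows, apart from one switch for each rigid component of sign $-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We modify $E$ and $F$ by (S), (R) and (L), starting with disjoint vertex sets. At each stage they share a finite set $K=E^0\cap F^0$ of vertices, with the same objects. Some of these are \emph{settled}, and no operation is ever performed at a settled vertex. We maintain the following conditions.
\begin{enumerate}
\item[(A)] The rows at a settled vertex $v$ are supported in $K$. They satisfy $E(v)=F(v)$ and $\ind_F(g_v^E)=v$, except at one switched pair in each rigid component of sign $-1$.
\item[(B)] For every component, $K\cap c_E=K\cap c_F$. If $c$ is finite and meets $K$, then $c_E=c_F$ and all its vertices are settled. If $c$ is finite and misses $K$, its two presentations of $\PP_c$ are the original ones, and it retains its twin pairs.
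\end{enumerate}
The index condition says that $(g_v^F)^{-1}g_v^E$ lies in the maximal divisible subgroup of $K_1(\PP)$. So it is symmetric in $E$ and $F$, and later operations preserve it.

We first give four ways to settle vertices of $E$ while changing only $F$. In Cases 2--4 we assume that every edge of $E$ leaving $c_E$ from a vertex to be settled ends in $K$, and we write $J$ for the hereditary set of vertices of $F$ that lie in $J_c$. The operations in those cases take place at vertices generating $\gen c$, so they affect no other component.

\smallskip
\emph{Case 1: a transient vertex $v\in K$, with $E(v)$ supported in $K$.}
Let $H$ be the set of vertices that $F(v)$ reaches in $F$. Then $v\notin H$. Follow any path from the support of $E(v)$ as far as its first unsettled vertex $u$. By (A), the same vertices $u\in K$ arise in both graphs. They lie in $\gen v=\gen{F(v)}$, and $u\ne v$ because $v$ is transient in $E$. If $u\notin H$, then $u$ is transient in $F$, and we expand its row until it is supported in $H$.

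After this, the set $H'$ of vertices reached in $F$ by $E(v)+F(v)$ omits $v$. The index of $g_v^E(g_v^F)^{-1}$ is supported in $H'$. By Lemma~\ref{chain}, it is the count of a chain in $F_{H'}$ from $F(v)$ to $E(v)$. Operation (R) along this chain settles $v$. No cycles are created or destroyed.

\smallskip
\emph{Case 2: a cyclic component $c$ that misses $K$.}
Let $v=v_1,\dots,v_n$ be the cycle in $E$. Going once round it gives an isomorphism $g:X_v\to X_{v+p}$, with $\gen p=J_c$. In $F$, expand round the cycle to replace it by a loop, with row $F(w)=w+q$ and $\gen q=J_c$. Both $X_v$ and $X_w$ have rank one in $\PP_c$. So $X_v\cong X_{w+b}$ for some $b$ supported on vertices reached by $q$.

If $u$ is a summand of $b$, expand $q$ to $u+q_1$ in the row at $w$, and add a source $w'$ with row $w+u$. Contract the row at $w$ to $w'+q_1$. Expand the row at $w'$ to $w'+u+q_1$, and contract it to $w'+q$. The loop has now moved to a vertex with object $X_{w+u}$. Repeating this, we may identify the vertex of the loop with $v$.

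Let $\sigma,\tau\in\operatorname{End}(X_v)$ be the cycle of $E$ and the loop of $F$, with ghost paths $\sigma^*,\tau^*$. Modulo the ideal $\mathfrak j$ of maps factoring through $J_c$, this ring is a Laurent polynomial ring in either of them. Hence $\tau\equiv\lambda\sigma^k$, with $\lambda\in\C^\times$ and $k=\pm1$. Then $\ind_F(g)=kv+x$ with $x$ supported in $J$. If $J_c=0$, we arrange $k=1$ by (L).

If $J_c\ne0$, then $k=1$ automatically. To see this, note that in either presentation an element $j\in\mathfrak j$ is a combination of terms $\mu\nu^*$ in which $\mu$ and $\nu$ leave the cycle. So $j\sigma^m=0=(\tau^*)^mj$ for large $m$. If $k=-1$, then $\tau^*=\lambda^{-1}\sigma+j$ for some $j\in\mathfrak j$. Choose $m$ with $j\sigma^m=0$, and put $j_0=\sigma^m(1-\sigma\sigma^*)\in\mathfrak j$. Then $(\tau^*)^lj_0=\lambda^{-l}\sigma^lj_0\ne0$ for all $l$, a contradiction.

Thus $p-q=\partial x$. By Lemma~\ref{chain} in $F_J$ and (R), we can arrange that $F(v)=v+p$ and $\ind_F(g)=v$. Add $v_n,\dots,v_2$ as sources, with their rows and isomorphisms from $E$, and contract the row at $v$ to $E(v)$. This settles $c$.

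\smallskip
\emph{Preparation for Cases 3 and 4.}
Let $c$ be non-cyclic. Suppose that we have added to $F$ finitely many sources generating $\gen c$, in such a way that these vertices together with $c_F\cup J$ form a hereditary set $H$. Fix a finite set $Y\subseteq H\setminus J$ of unsettled vertices, with $|Y|\ge3$. Below, $\partial$ and $\ind_F$ refer to this graph $F$.

A \emph{system} is a family $\xi=(\xi_v)_{v\in Y}$ in $\Z^{(H)}$ such that each $v+\partial\xi_v$ is nonzero and nonnegative, and the restrictions $\xi_v|_Y$ form a basis of $\Z^Y$ of determinant $1$. Put $\xi_u=u$ for $u\in H\setminus Y$, and let $F_\xi$ be the graph on $H$ with rows $v+\partial\xi_v$. Operation (R) at $v\in Y$, along a chain with count $x$, replaces $\xi_v$ by $\xi_v+\sum_ux_u\xi_u$. Systems related by such operations are called \emph{equivalent}. A system equivalent to the trivial one, $\xi_v=v$, gives a presentation in which $\ind_F(g_v)=\xi_v$.

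Let $M^\circ$ be the monoid of the graph obtained from $F_H$ by turning the vertices of $Y$ into sinks. It has the order unit $\sum_{v\in Y}(v+F(v))$. Call the row at $v\in Y$ \emph{large} if $\partial\xi_v$ is nonnegative and is an order unit of $M^\circ$. A large row reaches each vertex of $Y$ without using edges emitted by $Y$. Lemma~\ref{chain}, applied with $v$ turned into a sink, gives the following rule.
\begin{enumerate}
\item[($*$)] We may add to $\xi_v$ any integer combination of the $\xi_u$, $u\ne v$, provided that the new row is nonnegative, and that the old and new rows both reach vertices with large rows by paths avoiding $v$.
\end{enumerate}

\emph{Claim 1.} Suppose that $u\in Y$ lies in a non-cyclic component of $F_\xi$, is an order unit of $M_{F_\xi}$, and is reached by every vertex of $Y$. Suppose also that some $u'\in Y$ has row $u$. Then $\xi$ is equivalent to a system with large rows.

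Make $u,u'$ a twin pair by \eqref{twin}. When $u$ is turned into a sink, $u'$ is an order unit with $2u'\le u'$, so it dominates every element. The row at $u$ contains $u'$, and can therefore be made large. Now turn any other $v\in Y$ into a sink. Then $u$ absorbs an order unit, so it dominates every element. The row at $v$ still reaches $u$, because (R) preserves the monoid and $u$ lies on a cycle. So this row can be made large too, which proves Claim 1.

The Grothendieck group of $M^\circ$ is $\Z^{(H)}/\partial\Z^{(H\setminus Y)}$. Call $\eta\in\Z^Y$ \emph{positive} if the class of $\partial\eta$ is represented by an order unit. Equivalently, $\eta$ is the restriction of a vector giving a large row. If $\eta$ is positive and $\zeta$ is arbitrary, then $\zeta+N\eta$ is positive for large $N$, and its large row can be chosen to contain any prescribed finite set of vertices. This has the following consequence.
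\begin{enumerate}
\item[($**$)] If a proper direct summand of $\Z^Y$ contains a positive vector, then some positive vector is primitive modulo that summand.
\end{enumerate}

\emph{Claim 2.} All systems with large rows are equivalent.

By ($*$), only the restrictions to $Y$ matter, and we may perform any elementary operation that keeps the basis positive. Suppose that two positive bases share a vector $\eta$ in the same position. Modulo $\eta$ they differ by a product of elementary matrices. We perform these operations one at a time, adding large multiples of $\eta$ to stay positive, and correct the multiples of $\eta$ at the end. In general, let $\zeta,\zeta'$ be the first vectors of the two bases. By ($**$) there is a positive $\eta$ such that both $(\zeta,\eta)$ and $(\zeta',\eta)$ extend to bases. As $|Y|\ge3$, the extensions can be chosen positive and of determinant $1$. Three applications of the first case prove Claim 2.

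\smallskip
\emph{Case 3: a rigid component $c$ that misses $K$.}
Add the vertices of $c_E$ to $F$ as sources, with rows supported in $c_F\cup J$. Add two more sources $u',u''$, whose rows are a vertex of $c_F$ and a vertex of $c_E$ respectively. Let $Y=H\setminus J$. For $w\in c_F$, choose an isomorphism $h_w:X_w\to X_a$ with $a$ supported in $c_E\cup J$. Put
\[
\xi_v=\ind_F(g_v^E)\ \ (v\in c_E),\qquad \xi_w=\ind_F(h_w)\ \ (w\in c_F),\qquad\xi_{u'}=u',\quad\xi_{u''}=u''.
\]
The determinant of the restrictions to $Y$ is the sign of $c$. If it is $-1$, interchange the two vectors belonging to a twin pair in $c_E$, which switches that pair. In either case we obtain a system. Claim 1 applies both to it and to the trivial system, so they are equivalent by Claim 2. In the resulting presentation $c_E$ is the component, and the other vertices of $Y$ are transient. This settles $c$.

\smallskip
\emph{Case 4: a finite set $Z$ of unsettled vertices in an infinite component $c_E$.}
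Let $Z^+\subseteq c_E$ be any finite set containing $Z$, its out-neighbours in $c_E$, and $K\cap c_E$. Add $Z^+\setminus K$ to $F$ as sources, with rows supported in $c_F\cup J$. Add also a source $u'$ whose row is an unsettled vertex $u\in c_F$. Put $\rho_v=\ind_F(g_v^E)$ for $v\in Z$. Choose $Y$ with $|Y|\ge|Z|+3$, containing $u$, $u'$, and all unsettled vertices outside $J$ that lie in $Z^+$ or in the support of some $\rho_v$.

The vectors $\rho_v|_Y$ form part of a basis. To see this, temporarily add the remaining vertices of $F$ to $E$ as sources. Compose the map $U(w)=\ind_E(g_w^F)$ with the projection onto $\Z^Z$. The composite kills $J$, since indices respect hereditary sets. It kills the settled vertices of $c$ by (A). By \eqref{change}, it therefore sends $\rho_v|_Y$ to $v$.

By Claim 1 there are positive vectors. So by ($**$) we can complete the $\rho_v|_Y$ to a basis of determinant $1$ that has a positive vector $\eta$ in some position $u_0\notin Z$. We choose $\eta$ so that it has a large row containing all of $Z^+$. Add a large multiple of $\eta$ to the other basis vectors, and lift them to a system with large rows. By Claims 1 and 2, this system is equivalent to the trivial one.

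Now replace $\xi_v$ by $\rho_v$, for one $v\in Z$ at a time. To justify this by ($*$), take a shortest path in the infinite graph $E_c$ from $v$ to a vertex that is neither settled nor in $Z$. Its endpoint lies in $Y\setminus Z$, and so has a large row. Every intermediate vertex has either its row from $E$ or a large row. So $E(v)$ reaches a vertex with a large row while avoiding $v$, as required.

This settles $Z$. Every vertex of $Z^+$ reaches $u_0$ and is reached from it, so (B) holds.

\smallskip
\emph{The back-and-forth construction.}
We can now settle any finite $Z_0\subseteq E^0$ without changing its rows in $E$. Enlarge $Z_0$ by its out-neighbours, and then by all finite components that the resulting set meets. Let $Z$ be the set of unsettled vertices so obtained. If an out-neighbour $w\notin Z\cup K$ of $Z$ lies in a finite component, add a source $w'$ to $E$ with row $w$, and replace $w$ by $w'$ in all rows at $Z$. The vertex $w'$ is transient. This preserves (B) and leaves the rows at $Z_0$ alone.

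Let $\hat Z$ consist of $Z$ and its out-neighbours. Add the transient vertices of $\hat Z\setminus K$ to $F$ as sources. Treat the components containing unsettled vertices of $\hat Z$ by Cases 2--4, taking each after those it reaches. In Case 4, settle $Z\cap c_E$ and include $\hat Z\cap c_E$ in $Z^+$. Finally, settle the transient vertices of $Z$ by Case 1. The same procedure applies with $E$ and $F$ interchanged.

Alternating gives sequences of presentations $E_n$ and $F_n$. The rings $\varinjlim L_\Z(E_n)$ and $\varinjlim L_\Z(F_n)$ are countable. So we can choose the sets $Z_0$ in such a way that every vertex is eventually settled, and every element of either ring is eventually expressed in settled vertices, the edges they emit, and their adjoints. Let $E_\infty$ and $F_\infty$ have the settled rows. The natural map $L_\Z(E_\infty)\to\varinjlim L_\Z(E_n)$ is onto. It is injective by the graded uniqueness theorem \cite{Tom}, applied at each finite stage. Passing to enveloping $C^*$-algebras gives $C^*(E_\infty)=\varinjlim C^*(E_n)$. All the connecting maps are inclusions of full corners, which gives (1). Condition (A) gives (2).
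\end{proof}

\subsection{Proofs of the theorems}
A ring isomorphism or Morita equivalence between $L_\C(E)$ and $L_\C(F)$ makes the desingularisations $\tilde E$ and $\tilde F$ presentations of a single category $\PP$.

\begin{lemma}\label{units}
Suppose that $L_\C(E)\cong L_\C(F)$ as rings, and that $E_\infty,F_\infty$ satisfy Proposition~\ref{match}(1) for $\tilde E,\tilde F$ and differ only by switches at disjoint pairs. Then $C^*(E)\cong C^*(F)$. If there are no switches, then $\G_E\cong\G_F$.
\end{lemma}

\begin{proof}
Identify the two rings. Choose exhausting sequences $e_n$ and $f_n$ of finite sums of vertices of $E$ and $F$, such that $e_1\le f_1\le e_2\le f_2\le\cdots$ as idempotents. Represent the successive differences $e_1,\ f_1-e_1,\ e_2-f_1,\dots$ by vectors $a_1,a_2,\dots$ on the common vertex set. With $e_0=f_0=0$ and $a_0=0$, we have
\[
e_n-e_{n-1}=a_{2n-2}+a_{2n-1}\ \text{ in }M_{E_\infty},\qquad
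f_n-f_{n-1}=a_{2n-1}+a_{2n}\ \text{ in }M_{F_\infty}.
\]
Chains implement these equalities by unitary matrices with coefficients in $L_\Z(E_\infty)$ and $L_\Z(F_\infty)$. So $L_\Z(E)$ is $*$-isomorphic to the ring of finite block matrices over $L_\Z(E_\infty)$ whose $(i,j)$ block goes from $a_j$ to $a_i$. The algebra $C^*(E)$ is the completion of the corresponding algebra over $C^*(E_\infty)$. The same holds for $F$, with the same vectors $a_i$.

Lemma~\ref{switch} now gives the first assertion. If there are no switches, then $E_\infty=F_\infty$, so $L_\Z(E)\cong L_\Z(F)$ as $*$-algebras. By \cite[Theorem 1]{Car}, $\G_E\cong\G_F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ring}]
Part (b) follows from Proposition~\ref{match} and Lemma~\ref{units}.

For (a), first use (S) and \eqref{twin} to create a twin pair in every rigid component of $\tilde E$ and of $\tilde F$. The operations for different components involve disjoint sets of rows, so they can be performed simultaneously. Proposition~\ref{match} then applies whatever the signs are. By Lemma~\ref{switch}, $C^*(E)$ and $C^*(F)$ are full corners of isomorphic $C^*$-algebras, which proves the statement about Morita equivalence. The statement about isomorphism follows from Lemma~\ref{units}.
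\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Conditions (2), (3) and (4) are equivalent for every $S$ by \cite[Theorem 1]{Car}. Taking $S=R$ shows that they imply (1).

Assume (1). Extending scalars, we identify $L_\C(E)$ and $L_\C(F)$ as complex $*$-algebras. By Proposition~\ref{match} and Lemma~\ref{units}, it suffices to show that every rigid component $c$ of $\tilde E$ and $\tilde F$ has sign $+1$.

Each vertex $v$ of $\tilde E$ or $\tilde F$ is the range of a path $\mu$ starting at an original vertex. So $X_v$ can be represented by the projection $\mu\mu^*\in L_\C(E)$, and all the $g_v$ are then unitary for a single involution. The morphisms factoring through $J_c$ form a self-adjoint ideal. Hence the endomorphism algebra $\A$ of $\bigoplus_{v\in c_E\sqcup c_F}X_v$ in $\PP_c$ satisfies the hypotheses of Section~\ref{finite} for the graphs $\tilde E_c$ and $\tilde F_c$.

Let $d$ and $d'$ be the maps $-\partial$ on $\R^{c_E\sqcup c_F}$ for these two graphs with the sources added. The matrix $U$ defining the sign satisfies $d'=dU$. The identification of the cokernels through $K_0$ is the identity. By \eqref{change}, the identification of the kernels through $K_1$ is $U$. For an isomorphism $\theta:\ker d\to\coker d$, formula \eqref{rule1} gives
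\[
\eps(d',\theta U)=\det(U)\,\eps(d,\theta).
\]
By \eqref{rule2}, the added sources affect neither of these two signs. They are therefore equal by Proposition~\ref{orient}, and $\det U=1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AAS} G. Abrams, P. Ara and M. Siles Molina, \emph{Leavitt path algebras}, Lecture Notes in Math. 2191, Springer, 2017.
\bibitem{AT} G. Abrams and M. Tomforde, \emph{Isomorphism and Morita equivalence of graph algebras}, Trans. Amer. Math. Soc. 363 (2011).
\bibitem{ABC} P. Ara, M. Brustenga and G. Corti\~nas, \emph{$K$-theory of Leavitt path algebras}, M\"unster J. Math. 2 (2009).
\bibitem{AMP} P. Ara, M. A. Moreno and E. Pardo, \emph{Nonstable $K$-theory for graph algebras}, Algebr. Represent. Theory 10 (2007).
\bibitem{BD} B. Bilich and A. Dor-On, \emph{Graded classification of Leavitt path algebras in terms of strong shift equivalence}, arXiv:2609.11834.
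\bibitem{Boy} M. Boyle, \emph{Flow equivalence of shifts of finite type via positive factorizations}, Pacific J. Math. 204 (2002).
\bibitem{Car} T. M. Carlsen, \emph{$*$-isomorphism of Leavitt path algebras over $\Z$}, Adv. Math. 324 (2018).
\bibitem{CQ} J. Cuntz and D. Quillen, \emph{Cyclic homology and nonsingularity}, J. Amer. Math. Soc. 8 (1995).
\bibitem{DT} D. Drinen and M. Tomforde, \emph{The $C^*$-algebras of arbitrary graphs}, Rocky Mountain J. Math. 35 (2005).
\bibitem{ERRS} S. Eilers, G. Restorff, E. Ruiz and A. P. W. S{\o}rensen, \emph{The complete classification of unital graph $C^*$-algebras: geometric and strong}, Duke Math. J. 170 (2021).
\bibitem{Fra} J. Franks, \emph{Flow equivalence of subshifts of finite type}, Ergodic Theory Dynam. Systems 4 (1984).
\bibitem{JS} R. Johansen and A. P. W. S{\o}rensen, \emph{The Cuntz splice does not preserve $*$-isomorphism of Leavitt path algebras over $\Z$}, J. Pure Appl. Algebra 220 (2016).
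\bibitem{PS} A. Pressley and G. Segal, \emph{Loop groups}, Oxford University Press, 1986.
\bibitem{Rig} S. W. Rigby, \emph{Tensor products of Steinberg algebras}, arXiv:1811.10897.
\bibitem{Ror} M. R{\o}rdam, \emph{Classification of Cuntz--Krieger algebras}, $K$-Theory 9 (1995).
\bibitem{Rui} E. Ruiz, \emph{The Algebraic Kirchberg--Phillips Question for Leavitt path algebras}, arXiv:2407.19067.
\bibitem{RT} E. Ruiz and M. Tomforde, \emph{Classification of unital simple Leavitt path algebras of infinite graphs}, J. Algebra 384 (2013).
\bibitem{Sor} A. P. W. S{\o}rensen, \emph{Geometric classification of simple graph algebras}, Ergodic Theory Dynam. Systems 33 (2013).
\bibitem{Ste} B. Steinberg, \emph{A note on projections in \'etale groupoid algebras and diagonal preserving homomorphisms}, arXiv:2311.05694.
\bibitem{Tom} M. Tomforde, \emph{Leavitt path algebras with coefficients in a commutative ring}, J. Pure Appl. Algebra 215 (2011).
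\end{thebibliography}

\end{document}
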